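\documentclass[10pt]{article}
\usepackage{amsfonts,amssymb,amsmath,amsthm}
\theoremstyle{plain}
\newtheorem*{assumptionA}{Assumption A}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\allowdisplaybreaks
\newcommand{\e}{\mathcal E}
\newcommand{\F}{\mathcal F}
\newcommand{\R}{\mathbb R}
\newcommand{\E}{\mathbb E}

\title{The Dirichlet heat kernel in simply connected planar domains\\ and in Gromov hyperbolic domains}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove two-sided estimates for the Dirichlet heat kernel of an arbitrary simply connected planar domain. They hold at all times and up to the boundary, their constants are absolute, and they involve only the Poincar\'e distance and the distance to the boundary. The same estimates, written with the Green function, hold for uniformly elliptic operators in every Gromov hyperbolic domain of $\R^n$ that satisfies Hardy's inequality. Cusps, horns, the inside of a paraboloid and domains with infinitely many bottlenecks are included.
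\end{abstract}

\section{Introduction}

Two-sided estimates of the Dirichlet heat kernel with the exact boundary decay are known in $C^{1,1}$ domains \cite{Zh}, in Lipschitz domains \cite{Va} and in inner uniform domains. The last case is due to Gyrya and Saloff-Coste \cite{GS} and to Lierl and Saloff-Coste \cite{LS}; see \cite{Li} for an extension to fractals. In these estimates a Gaussian kernel is multiplied by
\[
\frac{h(x)h(y)}{h(x_{\sqrt t})h(y_{\sqrt t})}.
\]
Here $h$ is a harmonic profile or the ground state, and $x_{\sqrt t}$ is a point within distance about $\sqrt t$ of $x$ and at distance at least about $\sqrt t$ from the boundary.

In a strip, a cusp or a parabola such a point need not exist, and the measure $h^2dx$, on which the method of \cite{GS,LS} rests, need not be doubling. What is known for such domains is mostly of a different nature. It includes intrinsic ultracontractivity and large time limits \cite{DS,BD,Aik}, tails of exit times \cite{BDS}, the mean lifetime of conditioned Brownian motion \cite{BC,GMV}, and short time bounds in smooth convex domains \cite{Se}. Chen, Kim and Wang \cite{CKW} estimate the heat kernel of stable processes in horns, and report that they found no Brownian counterpart in the literature.

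We treat domains whose quasihyperbolic metric is Gromov hyperbolic and which satisfy Hardy's inequality. The results differ from earlier ones in three respects.

First, this class contains every simply connected planar domain other than the plane, with the same constants for all of them. Nothing is assumed about the boundary, the area or the inradius.

Second, the Green function enters the upper and the lower bound to the same power. Harnack chains and exponentially weighted energy estimates lose a constant factor in the logarithm of the kernel, and with it the rate of decay at the boundary. Here this rate is kept, however irregular it is.

Third, the proof uses no Doob transform and no doubling property up to the boundary. We compute the effect of a potential on the Green function as an integral along a geodesic, and recover the heat kernel from potentials of both signs.

To our knowledge, no estimate of this precision was available for general simply connected domains. The results do not contain those of \cite{GS,LS}: these works do not assume Hardy's inequality, and \cite{LS} allows non-symmetric forms.

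\subsection{Illustrative examples}

Let $U\subsetneq\R^2$ be a simply connected domain, with Dirichlet heat kernel $p(t,x,y)$ and Green function $G$. Let $\delta$ be the distance to $\partial U$ and $\rho$ the Poincar\'e distance of curvature $-1$. For $\lambda\ge0$ set
\[
\omega_\lambda(v)=\min\{\sqrt\lambda\,\delta(v),\lambda\delta(v)^2\}+\int_U e^{-2\rho(v,w)}\min\{\lambda,\delta(w)^{-2}\}\,dw,
\qquad
\psi_{xy}(\lambda)=\omega_\lambda(x)+\int_x^y\omega_\lambda\,d\rho,
\]
where the last integral is taken along the Poincar\'e geodesic. Given three points $x,z,y$ and $\alpha>0$, put $\psi=\psi_{xz}+\psi_{zy}$ and
\begin{equation}\label{I-intro}
I_\alpha=I_\alpha(t;x,z,y)=\sup_{\lambda\ge0}\big\{\alpha\psi(\lambda)-\lambda t\big\}
+\Big(\frac{\alpha t}{\delta(z)^2}-\psi\big(\delta(z)^{-2}\big)\Big)_+ .
\end{equation}
This quantity increases with $\alpha$, which plays the role of the constant in a Gaussian exponent.

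\begin{theorem}\label{th-plane}
There are absolute constants $a,A,C,K\in(0,\infty)$ with the following property. Let $U\subsetneq\R^2$ be a simply connected domain, and let $t>0$ and $x,y\in U$ satisfy $\rho(x,y)\ge20$ or $t\ge\delta(x)^2$. Then
\[
C^{-1}F_A\le p(t,x,y)\le CF_a,\qquad
F_\alpha=\frac1{t^2}\int_U e^{-\rho(x,z)-\rho(z,y)}\Big(1+\frac t{\delta(z)^2}\Big)e^{-I_\alpha}\,dz .
\]
For time averages, the same function $I_a$ governs both bounds:
\begin{align*}
\frac1t\int_t^{2t}p(s,x,y)\,ds&\le\frac C{t^2}\int_U e^{-\rho(x,z)-\rho(z,y)}e^{-I_a}\,dz,\\
\frac1t\int_{t/K}^{Kt}p(s,x,y)\,ds&\ge\frac1{Kt^2}\int_U e^{-\rho(x,z)-\rho(z,y)}e^{-KI_a}\,dz .
\end{align*}
\end{theorem}

In the excluded range the boundary is not felt and the free Gaussian bounds hold.

The formula describes a path that travels from $x$ to a point $z$, waits near $z$, and goes on to $y$. The journey has a natural duration, which depends on the width of the domain along the way and on the side chambers that it passes. The first term of $I_\alpha$ is the cost of travelling faster than this. The second is the cost of spending the remaining time near $z$. In an inner uniform domain the relevant points $z$ are the points $x_{\sqrt t}$ (Example \ref{ex-iu}). In general they may be much further than $\sqrt t$ from $x$ and $y$.

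The main step is an estimate of the resolvent kernel $G^\lambda=\int_0^\infty e^{-\lambda t}p\,dt$.

\begin{theorem}\label{th-plane2}
There are absolute constants $c,C\in(0,\infty)$ such that, in every simply connected domain $U\subsetneq\R^2$,
\[
c\,e^{-C\psi_{xy}(\lambda)}\le\frac{G^\lambda(x,y)}{G(x,y)}\le C\,e^{-c\psi_{xy}(\lambda)}
\qquad\text{for all }\lambda\ge0\text{ and }\rho(x,y)\ge6 .
\]
\end{theorem}

The lifetime of Brownian motion conditioned to go from $x$ to $y$ has density $p(\cdot,x,y)/G(x,y)$ and Laplace transform $G^\lambda(x,y)/G(x,y)$. The two theorems thus estimate the whole law of this lifetime, whose mean was related to hyperbolic geodesics in \cite{BC,GMV}.

\begin{remark}
Changing $\alpha$ amounts to multiplying both the exponent and the time by constants. The change of time cannot be avoided. In the strip $\R\times(0,\pi)$, for points of the midline at a large distance $R$ and for $t\ge1$, separation of variables shows that $p/G$ is comparable to $t^{-1/2}e^{-(R-2t)^2/4t}$. This is a narrow peak at $t=R/2$. Replacing $\Delta$ by $2\Delta$ moves the peak to $R/4$, but changes the Green function only by a factor $2$. Hence data known up to constants cannot locate the peak more precisely. The averaged bounds show that the theorem does capture its mass.
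\end{remark}

\subsection{Organization of the paper}

Section 2 fixes the setting, a Dirichlet space as in \cite{GS,LS}, and the hypotheses on the domain. Section 3 treats potentials of size at most $\delta^{-2}$. Section 4 proves the resolvent estimate. There the potential $\lambda$ can be far larger than $\delta^{-2}$, and a separate argument is needed. Section 5 contains the main results, Theorems \ref{th-main} and \ref{th-av}, and derives the two theorems above.

\section{The underlying space and the domain}

\subsection{Harnack-type Dirichlet spaces}

Let $X$ be a connected, locally compact, separable metrizable space with a Radon measure $\mu$ of full support. Let $(\e,\F)$ be a symmetric, strongly local, regular Dirichlet form on $L^2(X,\mu)$, with generator $L$ and energy measure $\Gamma$. We assume that its intrinsic distance $d$ is finite, is complete and induces the topology. We also assume that volume doubling and the Poincar\'e inequality hold on all balls; see \cite[Section 2]{LS}. The reader may take $X=\R^n$ and $L=\operatorname{div}(\mathsf A\nabla)$, with $\mathsf A$ symmetric, measurable and uniformly elliptic. In that case $d$ is comparable to the Euclidean distance.

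Fix a domain $U\subsetneq X$. Write $\delta(x)=d(x,X\setminus U)$, let $d_U$ be the inner distance, and let $\F^0(U)$ be the closure in $\F$ of the functions with compact support in $U$. Let $Z_t$ be the diffusion killed on leaving $U$; all functions are zero at the cemetery point. For a bounded measurable $V$, let $p^V$ be the continuous kernel of the semigroup
\[
P^V_tf(x)=\E_x[e_V(t)f(Z_t)],\qquad e_V(t)=\exp\Big(-\int_0^tV(Z_s)\,ds\Big),
\]
and let $G^V=\int_0^\infty p^V dt$. We omit $V$ when $V=0$, so that $p$ is the Dirichlet heat kernel of $U$. We write $G^V_\Omega$ when the process is also killed on leaving an open set $\Omega\subset U$.

The constants $c,C$, and those implicit in $\lesssim$ and $\simeq$, depend only on the doubling and Poincar\'e constants and on the constants in Assumption A below. We use three standard facts.
\begin{itemize}
\item[(F1)] Let $B(z,r)\subset U$ and $|V|\lesssim r^{-2}$ on $B(z,r)$. Non-negative solutions of $\partial_tu=Lu-Vu$ satisfy the parabolic Harnack inequality in cylinders over $B(z,r)$. Non-negative solutions of $-Lu+Vu=f$ in $B(z,r)$ satisfy $\sup u\lesssim\inf u+r^2\|f\|_\infty$ on $B(z,r/2)$. See \cite{St}, \cite[Section 5.1]{LS} and \cite{KL}.
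\item[(F2)] If $V\le\delta^{-2}$, and $x,y$ are joined by a curve of length $\ell$ on which $\delta\ge r$, then
\[
p^V(t,x,y)\gtrsim\mu\big(B(x,\min\{\sqrt t,r\})\big)^{-1}\exp\big(-C\ell^2/t-Ct/r^2\big).
\]
This follows from (F1) by the usual chain of balls within distance $r/2$ of the curve.
\item[(F3)] A locally Lipschitz function $\chi$ is locally in $\F$, and $d\Gamma(\chi,\chi)/d\mu$ is at most the square of its local Lipschitz constant \cite[Theorem 2.1]{KZ}.
\end{itemize}
We also use the identity
\begin{equation}\label{IMS}
\e(u,\chi^2u)=\e(\chi u,\chi u)-\int u^2\,d\Gamma(\chi,\chi).
\end{equation}

\begin{lemma}\label{lem-exit}
Let $F$ be closed in $U$, with entrance time $T$, and let $d_U(w,F)\ge R$. For $\lambda>0$,
\[
\E_w[e^{-\lambda T}]\lesssim\Big(1+\frac1{\sqrt\lambda\,\delta(w)}\Big)^Ce^{-\sqrt\lambda R/4}.
\]
\end{lemma}

\begin{proof}
We may assume that $\sqrt\lambda R\ge4$ and, by exhaustion, that $F$ is compact. Then $u=\E_\cdot[e^{-\lambda T}]$ is the $\lambda$-equilibrium potential of $F$ in $U$ \cite[Section 4.2]{FOT}. It lies in $\F^0(U)$, takes values in $[0,1]$ and solves $Lu=\lambda u$ off $F$. The function $\chi=(e^{\sqrt\lambda(R-d_U(w,\cdot))/2}-1)_+$ vanishes on $F$. Testing with $\chi^2u$ and using \eqref{IMS} gives
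\[
\lambda\int\chi^2u^2d\mu\le\int u^2d\Gamma(\chi,\chi)\le\frac\lambda2\int_{B(w,2R)}(\chi^2+1)u^2d\mu .
\]
Hence $\int\chi^2u^2d\mu\le\mu(B(w,2R))$. Let $r=\frac12\min\{\delta(w),\lambda^{-1/2}\}$. On $B(w,r)$ we have $\chi\gtrsim e^{\sqrt\lambda R/2}$ and, by (F1), $u\simeq u(w)$. Doubling now gives $u(w)^2\lesssim(R/r)^Ce^{-\sqrt\lambda R}$, which implies the claim.
\end{proof}

\subsection{Gromov hyperbolic domains}

The quasihyperbolic distance $k$ on $U$ is the length distance with element $dk=ds/\delta$. The space $(U,k)$ is proper and geodesic \cite[Chapter 2]{BHK}, and $\log\delta$ is $1$-Lipschitz for $k$. We write $[x,y]$ for a $k$-geodesic from $x$ to $y$.

\begin{assumptionA}
There are constants $C_H,\eta,C_G\ge1$ such that:
\begin{enumerate}
\item[\rm(i)] \emph{(Hardy)} $\int_Uf^2\delta^{-2}d\mu\le C_H\,\e(f,f)$ for all $f\in\F^0(U)$;
\item[\rm(ii)] \emph{(Gromov hyperbolicity)} each side of a geodesic triangle in $(U,k)$ lies within $k$-distance $\eta$ of the other two sides;
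\item[\rm(iii)] \emph{(Gehring--Hayman)} the $d$-length of $[x,y]$ is at most $C_G\,d_U(x,y)$.
\end{enumerate}
\end{assumptionA}

Assumption A is in force from now on.

\begin{example}\label{ex-A}
For a simply connected $U\subsetneq\R^2$, Assumption A holds with absolute constants. Part (i) is proved in \cite{An1}. Koebe's theorem gives $k/2\le\rho\le2k$, hence (ii). Part (iii) follows from the theorem of Gehring and Hayman \cite{GH}, since $k$-geodesics stay within bounded distance of Poincar\'e geodesics.

For any proper subdomain of $\R^n$, (ii) implies (iii); see \cite{BHK,BB} and \cite[Theorem 1.1]{KLM}. Condition (ii) holds for inner uniform domains and for quasiconformal images of a ball \cite{BHK}. Condition (i) holds under the capacity density condition \cite{An1}, and so for every convex domain. In particular, circular cylinders and solid paraboloids of revolution are covered in every dimension. Replacing $\Delta$ by a uniformly elliptic operator changes only the constants.
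\end{example}

We record three standard consequences of (ii). For a geodesic $\sigma:[0,N]\to U$ from $x$ to $y$, let
\[
\pi(w)=\tfrac12\big(k(x,w)+N-k(w,y)\big)\in[0,N].
\]
This function is $1$-Lipschitz for $k$, and $\pi(\sigma(u))=u$. There is a constant $C_1=C_1(\eta)\ge1$ such that:
\begin{itemize}
\item[(T1)] Let $\pi(w)\le u\le\pi(w')$. If $\pi(w')-\pi(w)\ge C_1$, or if one of $w,w'$ lies on $\sigma$, then $[w,w']$ passes within $k$-distance $C_1$ of $\sigma(u)$.
\item[(T2)] We have $\pi\ge\pi(w)-C_1$ on $[w,y]$.
\item[(T3)] If $N\ge1$, a curve from $x$ to $y$ that avoids the $k$-ball of radius $R$ about a point of $\sigma$ has $k$-length at least $2^{(R-1)/\eta}$.
\end{itemize}
The first two statements are evident in a tree and follow in general by tree approximation \cite[Chapter 2]{GdH}. The third is \cite[Proposition III.H.1.6]{BH}.

Call $f\ge0$ \emph{slowly varying} if $f(v)\simeq f(v')$ whenever $k(v,v')\le1$. For such a function we set
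\[
S_{xy}(f)=f(x)+\int_{[x,y]}f\,dk\ \simeq\sum_{0\le j\le N}f(\sigma(j)).
\]
By (ii), $S_{xy}(f)$ changes by at most a bounded factor if we choose another geodesic, exchange $x$ and $y$, or move them by a bounded $k$-distance. We fix a measurable choice of geodesics.

\section{Green functions}

\subsection{Consequences of Hardy's inequality}

Put $\varepsilon_0=1/(2C_H)$ and $\beta=1/(2\sqrt{C_H})$. A potential $V$ is \emph{admissible} if it is bounded and $-\varepsilon_0\delta^{-2}\le V\le\delta^{-2}$. All estimates below are uniform over admissible potentials.

\begin{definition}
Let $B_x$ be the closed $d$-ball of radius $\delta(x)/10$ about $x$. Set
\[
\varphi_x=\frac{\mathbf 1_{B_x}}{\mu(B_x)},\qquad m(x)=\frac{\delta(x)^2}{\mu(B_x)},\qquad d\nu(w)=\frac{d\mu(w)}{\mu(B_w)},
\]
\[
g^V(x,y)=\langle G^V\varphi_x,\varphi_y\rangle,\qquad q^V(x,y)=\frac{g^V(x,y)}{\sqrt{m(x)m(y)}} .
\]
\end{definition}

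Thus $g$ is the Green function with its pole averaged out. In $\R^n$ it is comparable to $\min\{G(x,y),\delta(x)^{2-n}\}$. The next lemma is an estimate of Agmon type.

\begin{lemma}\label{lem-agmon}
Let $V$ be admissible and let $\Omega$ be open with $B_x\subset\Omega\subset U$. Let $k_\Omega$ be the infimum of the $k$-lengths of curves in $\Omega$. Then
\[
\int_\Omega(G^V_\Omega\varphi_x)^2e^{2\beta k_\Omega(x,\cdot)}\delta^{-2}d\mu\lesssim m(x).
\]
\end{lemma}

\begin{proof}
For $\alpha,n>0$, let $u=G_\Omega^{V+\alpha}\varphi_x$ and $\chi=\exp(\beta\min\{k_\Omega(x,\cdot),n\})$. By (F3), $d\Gamma(\chi,\chi)\le\beta^2\chi^2\delta^{-2}d\mu$. Hardy's inequality then shows that multiplication by $\chi$ preserves $\F^0(\Omega)$. Testing the equation of $u$ with $\chi^2u$, we get from \eqref{IMS}
\[
(C_H^{-1}-\varepsilon_0-\beta^2)\|\chi u/\delta\|_2^2\le\|\delta\chi\varphi_x\|_2\,\|\chi u/\delta\|_2 .
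\]
The constant on the left is $1/(4C_H)$, and $\|\delta\chi\varphi_x\|_2^2\lesssim m(x)$. Let $\alpha\to0$ and $n\to\infty$.
\end{proof}

\begin{lemma}\label{lem-basic}
Let $V$ be admissible.
\begin{enumerate}
\item[\rm(i)] We have $g^V(x,y)\simeq G^V\varphi_x(y)$. This is comparable to $m(x)$ if $k(x,y)\le3$, and to $G^V(x,y)$ if $k(x,y)\ge1$. It is slowly varying in each variable.
\item[\rm(ii)] We have $\int q^V(x,w)^2e^{2\beta k(x,w)}d\nu(w)\lesssim1$ and $e^{-Ck(x,y)}\lesssim q^V(x,y)\lesssim e^{-\beta k(x,y)}$.
\item[\rm(iii)] For all $x,v,y$, we have $q^V(x,v)q^V(v,y)\lesssim q^V(x,y)$ and $g(x,v)\lesssim m(v)$.
\end{enumerate}
\end{lemma}

\begin{proof}
(i) Let $k(x,y)\le4$. Integrating (F2) over $\delta(x)^2\le t\le2\delta(x)^2$ gives $G^V\varphi_x(y)\gtrsim m(x)$. Lemma \ref{lem-agmon} gives $\inf_{B_y}G^V\varphi_x\lesssim m(x)$, and then (F1) gives $G^V\varphi_x(y)\lesssim m(x)$. For $k(x,y)\ge1$, apply (F1) to $G^V$ in each variable.

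(ii) The integral bound is Lemma \ref{lem-agmon} with $\Omega=U$. The pointwise bounds follow from it, from slow variation and from $q^V(x,x)\simeq1$.

(iii) Let $T$ be the entrance time of $B_v$ and let $H=\E_x[e_V(T);T<\infty]$. The strong Markov property and (i) give $G^V\varphi_v(x)\simeq m(v)H$ and $G^V\varphi_y(x)\gtrsim g^V(v,y)H$. Eliminating $H$ proves the first claim. The second follows since $H\le1$ when $V=0$.
\end{proof}

\subsection{Ancona's inequality}

The next result is due to Ancona \cite{An2}; see \cite{KL} for Dirichlet spaces. We include a proof to make the uniformity in $V$ explicit. It follows the halving argument of Gou\"ezel and Lalley \cite{GL}.

\begin{proposition}\label{pro-ancona}
If $V$ is admissible and $v$ lies within $k$-distance $C_1$ of $[x,y]$, then
\[
q^V(x,y)\simeq q^V(x,v)\,q^V(v,y).
\]
\end{proposition}

\begin{proof}
By Lemma \ref{lem-basic}, it suffices to prove the upper bound when $v\in[x,y]$ and $\max\{k(x,v),k(v,y)\}>4$. Parametrize the geodesic by $\sigma$ with $\sigma(0)=v$. Let $D_u$ be the closed $k$-ball of radius $|u|/10$ about $\sigma(u)$. With $h=G^V\varphi_v$, define for real $i,j\ge0$
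\[
M(i,j)=\sup\Big\{\frac{m(v)G^V(x',y')}{h(x')h(y')}:\ x'\in D_{-i},\ y'\in D_j\Big\}.
\]
We must bound $M(k(x,v),k(v,y))$. By Lemma \ref{lem-basic}, $M(i,j)\lesssim1$ when $2<\max\{i,j\}\le4$.

Let $i\ge j$ and $i>4$, and take $x'\in D_{-i}$, $y'\in D_j$. Let $\Omega=U\setminus D_{-i/2}$ and let $T$ be the entrance time of $D_{-i/2}$. Since $\E_{x'}[e_V(T)h(Z_T)]\le h(x')$,
\[
G^V(x',y')=G^V_\Omega(x',y')+\E_{x'}[e_V(T)G^V(Z_T,y')]\le G^V_\Omega(x',y')+M(i/2,j)\frac{h(x')h(y')}{m(v)} .
\]
A curve in $\Omega$ from $x'$ to $y'$ extends, inside $D_{-i}\cup D_j$, to a curve in $\Omega$ from $\sigma(-i)$ to $\sigma(j)$. Hence (T3) gives $k_\Omega(x',y')\ge c2^{ci}-i/5$. Both points are at $k$-distance at least $1$ from $D_{-i/2}$, so Lemma \ref{lem-agmon} and (F1) yield
\[
G^V_\Omega(x',y')\lesssim\sqrt{m(x')m(y')}\,e^{-\beta k_\Omega(x',y')}.
\]
On the other hand, $h(x')h(y')/m(v)\gtrsim\sqrt{m(x')m(y')}\,e^{-Ci}$. Therefore
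\[
M(i,j)\le M(i/2,j)+C\exp(Ci-c2^{ci}).
\]
The symmetric inequality holds when $j\ge i$ and $j>4$. Halve the larger index until both are at most $4$. The error terms have a bounded sum.
\end{proof}

\subsection{Perturbation by a potential}

For a bounded $W$ with $0\le W\le\delta^{-2}$, set
\[
b_W(v)=\frac1{m(v)}\int_Ug(v,w)^2W(w)\,d\mu(w)=\int_Uq(v,w)^2\,\delta(w)^2W(w)\,d\nu(w).
\]
By Lemma \ref{lem-basic}, $b_W$ is slowly varying and $b_W\lesssim1$.

\begin{proposition}\label{pro-pert}
For all $x,y\in U$ and all non-zero $\theta\in[-\varepsilon_0,1]$,
\[
\frac1\theta\log\frac{g(x,y)}{g^{\theta W}(x,y)}\simeq S_{xy}(b_W)\simeq\int_U\frac{g(x,w)g(w,y)}{g(x,y)}\,W(w)\,d\mu(w).
\]
\end{proposition}

Exponential lower bounds of this kind for perturbed Green functions hold in great generality \cite{GrH}. For negative potentials and quasi-metric kernels, matching upper bounds are proved in \cite{FNV}. We need upper bounds for both signs.

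\begin{proof}
By Hardy's inequality, $\mathcal K=\sqrt W\,G\sqrt W$ is a self-adjoint operator on $L^2(U,\mu)$ with $0\le\mathcal K\le C_H$. Put $f^\theta_x=\sqrt W\,G^{\theta W}\varphi_x$, which is in $L^2$ by Lemma \ref{lem-agmon}. The resolvent identity gives
\[
f^\theta_x=(1+\theta\mathcal K)^{-1}f^0_x,\qquad g^{\theta W}(x,y)=g(x,y)-\theta\langle(1+\theta\mathcal K)^{-1}f_x^0,f_y^0\rangle .
\]
The spectrum of $1+\theta\mathcal K$ lies in $[1/2,1+C_H]$. Hence
\begin{equation}\label{deriv}
\|f_v^\theta\|_2^2\simeq\|f^0_v\|_2^2\simeq m(v)b_W(v),\qquad-\frac d{d\theta}g^{\theta W}(x,y)=\langle f^\theta_x,f^\theta_y\rangle .
\end{equation}

Write $q^\theta=q^{\theta W}$, and let $v_j=\sigma(j)$ be the points of $[x,y]$ with integer parameter. Given $w\in U$, let $v=\sigma(\pi(w))$. By (T1), $v$ lies within $C_1$ of $[w,x]$, of $[w,y]$ and of every $[w,v_j]$. Also $\sum_jq^\theta(v_j,v)^2\simeq1$, by Lemma \ref{lem-basic}(ii). Proposition \ref{pro-ancona} therefore gives
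\[
\frac{q^\theta(x,w)q^\theta(w,y)}{q^\theta(x,y)}\simeq q^\theta(v,w)^2\simeq\sum_jq^\theta(v_j,w)^2 .
\]
Integrate against $\delta^2W\,d\nu$ and use \eqref{deriv}. The result is
\[
-\frac d{d\theta}\log g^{\theta W}(x,y)=\frac{\langle f^\theta_x,f^\theta_y\rangle}{g^{\theta W}(x,y)}\simeq\sum_j\frac{\|f^\theta_{v_j}\|_2^2}{m(v_j)}\simeq S_{xy}(b_W),
\]
uniformly in $\theta\in[-\varepsilon_0,1]$. Integration in $\theta$ proves the first comparison. The case $\theta=0$ is the second.
\end{proof}

\section{The resolvent kernel}

\begin{definition}\label{def-psi}
For $\lambda\ge0$, let $W_\lambda=\min\{\lambda,\delta^{-2}\}$ and $\kappa=\sqrt\lambda\,\delta$. Set
\[
\omega_\lambda=\min\{\kappa,\kappa^2\}+b_{W_\lambda},\qquad\psi_{xy}(\lambda)=S_{xy}(\omega_\lambda).
\]
\end{definition}

The function $\omega_\lambda$ is slowly varying. It is continuous and increasing in $\lambda$, with $\omega_0=0$ and $\omega_{4\lambda}\le4\omega_\lambda$. Moreover,
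\begin{equation}\label{omega}
\min\{\kappa^2,1\}\lesssim b_{W_\lambda}\lesssim1,\qquad\kappa-1\le\omega_\lambda\lesssim1+\kappa .
\end{equation}
The first inequality comes from restricting the integral that defines $b_{W_\lambda}(v)$ to $B_v$.

\begin{theorem}\label{th-res}
For all $\lambda\ge0$ and $x,y\in U$, we have $G^\lambda(x,y)\gtrsim g(x,y)e^{-C\psi_{xy}(\lambda)}$. If $k(x,y)\ge3$, then also $G^\lambda(x,y)\lesssim g(x,y)e^{-c\psi_{xy}(\lambda)}$.
\end{theorem}

It suffices to treat $\lambda>0$, and we fix $\lambda$ for the rest of this section. The constant potential $\lambda$ exceeds $\delta^{-2}$ where $\kappa>1$, so Proposition \ref{pro-ancona} does not apply to $G^\lambda$.

\subsection{The lower bound}

Let
\[
\underline r(x,y)=g(x,y)^{-1}\inf\{G^\lambda(x',y'):x'\in B_x,\ y'\in B_y\}.
\]
We establish three properties of this ratio.

\emph{(a) If $v\in[x,y]$, then $\underline r(x,y)\gtrsim\underline r(x,v)\,\underline r(v,y)$.}
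Let $T$ be the entrance time of $B_v$. For $x'\in B_x$ and $y'\in B_y$,
\[
g(x,v)\underline r(x,v)\le G^\lambda\varphi_v(x')\lesssim m(v)\E_{x'}[e^{-\lambda T}],\qquad
G^\lambda(x',y')\ge g(v,y)\underline r(v,y)\E_{x'}[e^{-\lambda T}].
\]
Now use $g(x,y)\simeq g(x,v)g(v,y)/m(v)$.

\emph{(b) If $k(v,v')\le2$, then $\underline r(v,v')\gtrsim e^{-C\kappa(v)}$.}
Multiply (F2) by $e^{-\lambda t}$ and integrate over $[\tau,2\tau]$, where $\tau=\delta(v)^2/(1+\kappa(v))$.

\emph{(c) There is $\varepsilon_1\in(0,1)$ such that $\underline r(v,v')\gtrsim1$ whenever $k(v,v')\ge1$ and $\psi_{vv'}(\lambda)\le\varepsilon_1$.}
Here $\kappa\lesssim1$ near $v$ and $v'$. By (F1), it suffices to bound $\langle G^\lambda\varphi_{v'},\varphi_v\rangle$ from below. Let $W=W_\lambda$ and let $T$ be the entrance time of $F=\{\kappa\ge1\}$. Since $W=\lambda$ off $F$,
\[
G^\lambda\varphi_{v'}(w)\ge G^W\varphi_{v'}(w)-\E_w[G\varphi_{v'}(Z_T)].
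\]
Put $f=G(W\,G\varphi_{v'})$. For $\xi\in F$ we have $W\simeq\delta(\xi)^{-2}$ on $B_\xi$ and $\int_{B_\xi}G(\xi,\cdot)\,d\mu\simeq\delta(\xi)^2$. Hence $G\varphi_{v'}\lesssim f$ on $F$. As $f$ is a potential, $\E_w[G\varphi_{v'}(Z_T)]\lesssim f(w)$. Proposition \ref{pro-pert} gives
\[
\langle G^\lambda\varphi_{v'},\varphi_v\rangle\ge g^W(v,v')-C\int W\,G\varphi_v\,G\varphi_{v'}\,d\mu\ge g(v,v')\big(e^{-C\varepsilon_1}-C\varepsilon_1\big).
\]
This proves (c) for small $\varepsilon_1$.

If $k(x,y)<1$, the lower bound follows from (b) and \eqref{omega}. Otherwise, cut $[x,y]$ into segments of $k$-length between $1$ and $2$. Call $\int\omega_\lambda\,dk$ the weight of an arc, and choose $\varepsilon_2$ so small that (c) applies to every union of consecutive segments of weight at most $\varepsilon_2$. Group the segments into as few consecutive blocks as possible, each block being a single segment or having weight at most $\varepsilon_2$. Two adjacent blocks then have total weight greater than $\varepsilon_2$. So there are at most $1+2\psi_{xy}(\lambda)/\varepsilon_2$ blocks. Apply (a) at their ends, and (b) or (c) to each block. In view of \eqref{omega}, this gives $\underline r(x,y)\gtrsim e^{-C\psi_{xy}(\lambda)}$. \qed

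\subsection{The upper bound}

Let $N=k(x,y)\ge3$, and let $\sigma$ and $\pi$ be as in Section 2.2. Write $\kappa(u)=\kappa(\sigma(u))$ for $u\in[0,N]$, and $\kappa(u)=0$ for $u<0$. Put $r(w)=G^\lambda(w,y)/G(w,y)$ and
\[
M(u)=\sup\{r(w):\pi(w)\le u\}\quad(0\le u\le N-1),\qquad M(u)=r(x)\quad(u<0).
\]
The function $M$ is non-decreasing and at most $1$. We show that it drops across every stretch of the geodesic where $\kappa$ is large on average.

\begin{lemma}\label{lem-cross}
There are constants $K_0,\ell_0\ge1$ and $c>0$ such that, if
\[
1\le b\le N-1,\qquad\kappa(b)\ge1,\qquad\ell\ge\ell_0,\qquad\int_{b-\ell}^b\kappa(u)\,du\ge K_0\ell,
\]
then $M(b-2\ell)\le e^{-c\ell}M(b)$.
\end{lemma}

\begin{proof}
We take $\ell_0\ge16C_1$ and increase it at the end. Let $v=\sigma(b)$, let $T$ be the entrance time of $\{\pi=b\}$, and set
\[
h(w)=\E_w[e^{-\lambda T}G(Z_T,y)].
\]
If $\pi(w)<b$, the set $\{\pi=b\}$ separates $w$ from $y$. Hence
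\[
G^\lambda(w,y)=\E_w[e^{-\lambda T}G^\lambda(Z_T,y)]\le M(b)h(w).
\]
It suffices to prove that $h(w)\lesssim e^{-c\ell}G(w,y)$ for the points $w$ that define $M(b-2\ell)$. Note that $k(\cdot,y)\ge1$ on $\{\pi\le b\}$, so that $G^V(\cdot,y)\simeq g^V(\cdot,y)$ there for admissible $V$.

\emph{Step 1. Suppose that $k(w,v)\le2\ell$, and that $w=x$ or $\pi(w)\le b-\ell$. Then $h(w)\lesssim e^{-\ell}G(w,y)$.}

Let $\pi(\xi)=b$. By (T1), Proposition \ref{pro-ancona} and Lemma \ref{lem-basic},
\[
G(\xi,y)\simeq\frac{g(\xi,v)g(v,y)}{m(v)}\lesssim g(v,y)\lesssim e^{C\ell}G(w,y).
\]
The geodesic $[w,\xi]$ has $k$-length at least $1$. By (T1), it passes within $C_1$ of $\sigma(u)$ whenever $\max\{0,b-\ell\}\le u\le b$. Its $d$-length is therefore at least a constant times the $d$-length of this part of $\sigma$. Assumption A(iii) gives
\[
\sqrt\lambda\,d_U(w,\xi)\gtrsim\int_{b-\ell}^b\kappa(u)\,du\ge K_0\ell .
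\]
Also $\sqrt\lambda\,\delta(w)\ge e^{-2\ell}\kappa(b)\ge e^{-2\ell}$. By Lemma \ref{lem-exit}, $h(w)\lesssim e^{C\ell-cK_0\ell}G(w,y)$, with $c$ and $C$ independent of $K_0$. We fix $K_0$ so that $cK_0\ge C+1$.

If $b<2\ell$, Step 1 with $w=x$ is all that is needed. Assume from now on that $b\ge2\ell$ and $\pi(w)\le b-2\ell$. Let $D$ be the closed $k$-ball of radius $\ell/4$ about $\sigma(b-3\ell/2)$, with entrance time $T_D$. Step 1 applies at every point of $D$, and $\E_w[G(Z_{T_D},y)]\le G(w,y)$. The strong Markov property gives
\begin{equation}\label{split}
h(w)\le Ce^{-\ell}G(w,y)+\E_w[G(Z_T,y);\,T<T_D].
\end{equation}

\emph{Step 2. The paths that miss $D$.}

Consider the admissible potential $W=\delta^{-2}\mathbf 1_D$. By Lemma \ref{lem-basic}(ii), $b_W\lesssim e^{-2\beta k(\cdot,D)}$. Let $\pi(\xi)=b$. Since $\pi\le b-5\ell/4$ on $D$, (T2) shows that $[\xi,y]$ stays at $k$-distance at least $\ell$ from $D$. For $R\ge\ell$, the part of this geodesic within $R$ of $D$ has $k$-length at most $3R$. Thus $S_{\xi y}(b_W)\lesssim1$, and Proposition \ref{pro-pert} gives $G(\xi,y)\lesssim G^W(\xi,y)$. Since $e_W(T)=1$ when $T<T_D$,
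\[
\E_w[G(Z_T,y);\,T<T_D]\lesssim\E_w[e_W(T)G^W(Z_T,y)]\le G^W(w,y).
\]
On the other hand, by (T1), $[w,y]$ passes within $C_1$ of the centre of $D$. It therefore contains an arc of $k$-length $\ell/8$ all of whose points $v'$ satisfy $B_{v'}\subset D$. On this arc $b_W\gtrsim1$. Proposition \ref{pro-pert} now gives $G^W(w,y)\lesssim e^{-c\ell}G(w,y)$.

Together with \eqref{split}, this proves that $M(b-2\ell)\le Ce^{-c\ell}M(b)$. Halving $c$ and increasing $\ell_0$ removes the factor $C$.
\end{proof}

To finish the proof of Theorem \ref{th-res}, we select disjoint stretches by a rising sun argument. Let $K_1=eK_0\ell_0$ and $E=\{u\in[1,N-1]:\kappa(u)\ge K_1\}$. For $b\in E$ we have $\int_{b-1}^b\kappa\ge K_0\ell_0$, because $\log\kappa$ is $1$-Lipschitz on $[0,N]$. So the largest $\ell$ with $\int_{b-\ell}^b\kappa\ge K_0\ell$, which we call $\ell(b)$, is at least $\ell_0$. By maximality,
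\[
\int_{b-2\ell(b)}^b\kappa(u)\,du\le2K_0\ell(b).
\]
Let $b_1=\max E$ and $b_{i+1}=\max\big(E\cap(-\infty,b_i-2\ell(b_i)]\big)$, for as long as these sets are non-empty. The intervals $[b_i-2\ell(b_i),b_i]$ cover $E$ and have disjoint interiors. Lemma \ref{lem-cross} gives
\[
r(x)\le\exp\Big(-c\sum_i\ell(b_i)\Big)\le\exp\Big(-\frac c{2K_0}\int_E\kappa(u)\,du\Big).
\]
Since $G^\lambda\le G^{W_\lambda}$, Proposition \ref{pro-pert} also gives $r(x)\lesssim\exp(-cS_{xy}(b_{W_\lambda}))$. Finally, \eqref{omega} shows that $\omega_\lambda\lesssim b_{W_\lambda}$ where $\kappa<K_1$. Hence
\[
\psi_{xy}(\lambda)\simeq\int_1^{N-1}\omega_\lambda(\sigma(u))\,du\lesssim S_{xy}(b_{W_\lambda})+\int_E\kappa(u)\,du .
\]
The geometric mean of the two bounds on $r(x)$ is the desired estimate. \qed

\section{Estimates for the Dirichlet heat kernel}

\subsection{Main results}

Given $x,z,y\in U$, let $\psi=\psi_{xz}+\psi_{zy}$ as in Definition \ref{def-psi}, and let $\lambda_z=\delta(z)^{-2}$. For $\alpha,t>0$, set
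\[
J_\alpha(t)=\sup_{\lambda\ge0}\{\alpha\psi(\lambda)-\lambda t\},\qquad I_\alpha=J_\alpha(t)+\big(\alpha\lambda_zt-\psi(\lambda_z)\big)_+ .
\]
These numbers are finite by \eqref{omega}. They depend only on the geometry of $U$ and on its Green function.

\begin{theorem}\label{th-main}
Under Assumption A, there are constants $a\in(0,1)$ and $A,C\ge1$ such that, if
\begin{equation}\label{range}
k(x,y)\ge10\quad\text{or}\quad t\ge\delta(x)^2,
\end{equation}
then $C^{-1}F_A(t,x,y)\le p(t,x,y)\le CF_a(t,x,y)$, where
\[
F_\alpha(t,x,y)=\frac1{t^2}\int_Ug(x,z)g(z,y)\Big(1+\frac t{\delta(z)^2}\Big)e^{-I_\alpha}\,d\mu(z).
\]
The constants depend only on $C_H,\eta,C_G$ and on the doubling and Poincar\'e constants.
\end{theorem}

When \eqref{range} fails, (F2) and the Gaussian upper bound on $X$ show that $p$ satisfies the same two-sided Gaussian bounds as the heat kernel of $X$.

\begin{theorem}\label{th-av}
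Under Assumption A and \eqref{range}, with $a$ as in Theorem \ref{th-main},
\begin{equation}\label{av-up}
\frac1t\int_t^{2t}p(s,x,y)\,ds\le\frac C{t^2}\int_Ug(x,z)g(z,y)e^{-I_a}\,d\mu(z).
\end{equation}
Conversely, for each $\alpha\in(0,1]$ there is $K$, depending only on $\alpha$ and on the same constants, such that
\begin{equation}\label{av-low}
\frac1t\int_{t/K}^{Kt}p(s,x,y)\,ds\ge\frac1{Kt^2}\int_Ug(x,z)g(z,y)e^{-KI_\alpha}\,d\mu(z).
\end{equation}
\end{theorem}

Since $p(t,x,x)$ decreases with $t$, no average is needed on the diagonal.

\begin{corollary}
For $t\ge\delta(x)^2$, with $I_a=I_a(t;x,z,x)$,
\[
p(2t,x,x)\le\frac C{t^2}\int_Ug(x,z)^2e^{-I_a}d\mu(z),\qquad p(t/K,x,x)\ge\frac1{K^2t^2}\int_Ug(x,z)^2e^{-KI_a}d\mu(z).
\]
\end{corollary}

We use two elementary properties of the exponents. First, for $M\ge1$,
\begin{equation}\label{scale}
MJ_\alpha(t)\le MJ_\alpha(t/M)=J_{M\alpha}(t).
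\end{equation}
Second, suppose that $I'_\alpha$ is built in the same way from a function $\psi'\simeq\psi$ and a number $\lambda_z'\simeq\lambda_z$. Since $\psi(4\lambda)\le4\psi(\lambda)$, we have $\psi'(\lambda'_z)\simeq\psi(\lambda_z)$, and hence
\begin{equation}\label{robust}
I'_{\alpha/C}\le I_\alpha\le I'_{C\alpha}.
\end{equation}

\subsection{Lower bounds}

\begin{lemma}\label{lem-leg}
There is $A_0\ge1$ such that, for all $x,z,y\in U$ and $t>0$,
\begin{align}
\int_0^tp(s,x,z)\,ds&\gtrsim g(x,z)e^{-J_{A_0}(t)},\label{leg1}\\
p(t,x,z)&\gtrsim t^{-1}g(x,z)e^{-J_{A_0}(t)-C\lambda_zt}.\label{leg2}
\end{align}
The same bounds hold for the pair $(z,y)$.
\end{lemma}

\begin{proof}
Suppose first that $k(x,z)<1$. By (F2),
\[
p(s,x,z)\gtrsim s^{-1}g(x,z)\exp\big(-C\delta(z)^2/s-C\lambda_zs\big).
\]
By \eqref{omega}, $\psi(\lambda)\ge\sqrt\lambda\,\delta(z)-1$, so that $J_1(t)\ge\delta(z)^2/(4t)-1$. With \eqref{scale}, this gives \eqref{leg2}. Integrating over $[\tau/2,\tau]$, where $\tau=\min\{t,\delta(z)^2\}$, gives \eqref{leg1}.

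Now let $k(x,z)\ge1$, so that $G(x,z)\simeq g(x,z)$. By Theorem \ref{th-res} there are $c_0\in(0,1)$ and $C_0$ such that
\[
\int_0^tp(s,x,z)\,ds\ge G^\lambda(x,z)-e^{-\lambda t}G(x,z)\ge G(x,z)\big(c_0e^{-C_0\psi(\lambda)}-e^{-\lambda t}\big).
\]
As $\psi$ is continuous and $\psi(\lambda)=O(\sqrt\lambda)$ at infinity, we can choose $\lambda$ with $\lambda t=C_0\psi(\lambda)+\log(2/c_0)$. The last bracket then equals $e^{-\lambda t}$. Moreover $\lambda t=2\lambda t-\lambda t\le J_{2C_0}(t)+2\log(2/c_0)$. This proves \eqref{leg1}.

The function $p(\cdot,x,\cdot)$, extended by zero to negative times, solves the heat equation in $\R\times B(z,\delta(z)/2)$. Applying the parabolic Harnack inequality at most $C(1+\lambda_zt)$ times gives $p(s,x,z)\lesssim e^{C\lambda_zt}p(t,x,z)$ for all $s\le t/2$. Integrate in $s$, and use \eqref{leg1} at time $t/2$ and \eqref{scale}. This gives \eqref{leg2} after increasing $A_0$.
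\end{proof}

\begin{proof}[Proof of the lower bound in Theorem \ref{th-main}]
The semigroup property, \eqref{leg2} at time $t/2$ and \eqref{scale} give
\[
p(t,x,y)\gtrsim\frac1{t^2}\int_Ug(x,z)g(z,y)\exp\big(-J_{2A_0}(t)-C\lambda_zt\big)\,d\mu(z).
\]
For $A\ge2$, the inequality $J_A(t)\ge A\psi(\lambda_z)-\lambda_zt$ shows that
\[
I_A\ge\tfrac12J_A(t)+(A-\tfrac12)\lambda_zt .
\]
For large $A$, \eqref{scale} shows that this is at least $J_{2A_0}(t)+C\lambda_zt+\log(1+\lambda_zt)$.
\end{proof}

\begin{proof}[Proof of \eqref{av-low}]
Constants may now depend on $\alpha$. By the semigroup property,
\[
\int_{t/K}^{Kt}s\,p(s,x,y)\,ds=\int_UR(z)\,d\mu(z),\qquad R(z)=\iint_{t/K\le s+s'\le Kt}p(s,x,z)p(s',z,y)\,ds\,ds' .
\]
It suffices to find $K$ such that $R(z)\gtrsim g(x,z)g(z,y)e^{-CI_\alpha}$; we may then increase $K$ to absorb the constants. Let $M=A_0/\alpha$ and $K\ge4M$. By \eqref{scale}, $J_{A_0}(s)\le MJ_\alpha(t)\le MI_\alpha$ for all $s\ge Mt$. Let $K_2\ge2/\alpha$ be a large constant.

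Suppose that $\lambda_zt\le K_2(1+I_\alpha)$. Then it is enough to integrate \eqref{leg2} over $s,s'\in[Mt,2Mt]$.

Suppose instead that $\lambda_zt>K_2(1+I_\alpha)$. Then $\psi(\lambda_z)\ge\alpha\lambda_zt-I_\alpha\ge\alpha\lambda_zt/2$. By symmetry we may assume that $\psi_{zy}(\lambda_z)\ge\alpha\lambda_zt/4$. For large $K_2$ this forces $k(z,y)\ge3$, by \eqref{omega}. If $K$ is large in terms of $\alpha$, Theorem \ref{th-res} gives
\[
\int_0^{t/K}p(s',z,y)\,ds'\le e^{\lambda_zt/K}G^{\lambda_z}(z,y)\lesssim g(z,y)e^{-c\alpha\lambda_zt}\le g(z,y)e^{-c\alpha K_2(1+I_\alpha)} .
\]
By \eqref{leg1}, the integral over $[0,Mt]$ is at least $c\,g(z,y)e^{-MI_\alpha}$. For large $K_2$, at least half of it therefore comes from $[t/K,Mt]$. Integrate $s'$ over this interval and $s$ over $[0,Mt]$, using \eqref{leg1} once more.
\end{proof}

\subsection{Upper bounds}

Fix $(t,x,y)$ satisfying \eqref{range}. For $z\in U$ and admissible $V$, let
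\[
Q_z^V(\tau)=\int_{B_z}\int_0^\tau p^V(s,x,w)\,p^V(\tau-s,w,y)\,ds\,d\mu(w).
\]
To prove the pointwise and averaged bounds together, we write, for $f\ge0$,
\[
[f]_z=\frac{f(t)}{\lambda_z+t^{-1}}+\int_t^{2t}f(\tau)\,d\tau .
\]

\begin{lemma}\label{lem-Q}
\begin{enumerate}
\item[\rm(i)] If $t\gtrsim\delta(z)^2$, then $[Q^V_z]_z\lesssim\mu(B_z)\,g^V(x,z)g^V(z,y)$.
\item[\rm(ii)] There is $a_0\in(0,1)$ such that $[Q_z^0]_z\lesssim\mu(B_z)\,g(x,z)g(z,y)e^{-2J_{a_0}(t)}$ for every $z$.
\end{enumerate}
\end{lemma}

\begin{proof}
Both parts use
\begin{equation}\label{otherleg}
\int_{B_z}\int_0^\infty p^V(s,x,w)\,ds\,d\mu(w)=\mu(B_z)G^V\varphi_z(x)\simeq\mu(B_z)g^V(x,z).
\end{equation}

(i) Let $r=\delta(z)$. For $s\ge t/2$ and $w\in B_z$, (F1) gives
\[
p^V(s,w,y)\lesssim r^{-2}\int_{s+r^2}^{s+2r^2}P_u^V\varphi_z(y)\,du .
\]
Hence $\sup_{s\ge t/2}p^V(s,w,y)\lesssim\lambda_zg^V(z,y)$ and $\int_{t/2}^\infty p^V(s,w,y)\,ds\lesssim g^V(z,y)$. For $\tau\ge t$, one of the times $s$ and $\tau-s$ is at least $t/2$. Use these bounds for the corresponding factor and \eqref{otherleg} for the other.

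(ii) Call $[x,z]$ or $[z,y]$ long if its $k$-length is at least $4$. If neither is long, \eqref{range} gives $t\gtrsim\delta(z)^2$. In that case $\psi(\lambda)\lesssim1+\sqrt\lambda\,\delta(z)$, so $J_1(t)\lesssim1$ and (i) applies.

Suppose that $[z,y]$ is long, and let $w\in B_z$, so that $k(w,y)\ge3$. For every $\lambda\ge0$, Theorem \ref{th-res} gives
\[
H(w):=\int_0^{2t}p(s,w,y)\,ds\le e^{2\lambda t}G^\lambda(w,y)\lesssim g(z,y)e^{2\lambda t-c\psi_{zy}(\lambda)} .
\]
Extend $p(\cdot,\cdot,y)$ by zero to negative times and apply (F1) at the scale $\min\{\delta(z),\sqrt t\}/10$. This gives $p(s,w,y)\lesssim(\lambda_z+t^{-1})H(w)$ for $s\le t$. With \eqref{otherleg}, we obtain
\[
[Q_z^0]_z\lesssim\mu(B_z)\,g(x,z)g(z,y)\,e^{2\lambda t-c\psi_{zy}(\lambda)} .
\]
The same bound holds with $\psi_{xz}$ if $[x,z]$ is long. If it is not, then $\psi_{xz}(\lambda)\simeq\omega_\lambda(z)\le\psi_{zy}(\lambda)$. In both cases we may replace $\psi_{zy}$ by $\psi$ after decreasing $c$. Now minimize over $\lambda$.
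\end{proof}

\begin{proof}[Proof of the upper bound in Theorem \ref{th-main} and of \eqref{av-up}]
Cover $U$ by Whitney balls $B_z$, $z\in\mathcal Z$, with bounded overlap. Let $\tau\in[t,2t]$. Let $\Pi_\tau$ be the bridge measure of $Z$ from $x$ to $y$ in time $\tau$, with total mass $p(\tau,x,y)$ \cite{FPY}. The Feynman--Kac formula reads
\[
Q_z^V(\tau)=\int_0^\tau\Pi_\tau\big[e_V(\tau);\,Z_s\in B_z\big]\,ds .
\]

For a given path, call $s\in[0,\tau]$ \emph{high} if the set $\{u\in[0,\tau]:\delta(Z_u)\le\delta(Z_s)\}$ has measure at least $\tau/2$. This means that $\delta(Z_s)$ is at least the lower median of $\delta$ along the path. So the high times have measure at least $\tau/2$, and
\begin{equation}\label{median}
\frac t2\,p(\tau,x,y)\le\sum_{z\in\mathcal Z}R_z(\tau),\qquad R_z(\tau)=\int_0^\tau\Pi_\tau\big(s\text{ is high},\ Z_s\in B_z\big)\,ds .
\end{equation}

Fix $z$ and let $W=W_{\lambda_z}$. If $s$ is high and $Z_s\in B_z$, then $W(Z_u)\ge\lambda_z/2$ on a set of times of measure at least $t/2$. Hence $\int_0^\tau W(Z_u)\,du\ge\lambda_zt/4$. For $0<\varepsilon\le\varepsilon_0$, it follows that
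\[
R_z\le Q^0_z\qquad\text{and}\qquad R_z\le e^{-\varepsilon\lambda_zt/4}Q_z^{-\varepsilon W}.
\]
By Proposition \ref{pro-pert}, we can fix $\varepsilon$ so small that
\[
g^{-\varepsilon W}(x,z)\,g^{-\varepsilon W}(z,y)\le g(x,z)g(z,y)\,e^{2\psi(\lambda_z)} .
\]
Write $\mathcal G_z=\mu(B_z)g(x,z)g(z,y)$. Lemma \ref{lem-Q} gives
\[
[R_z]_z\lesssim\mathcal G_z\,e^{-2J_{a_0}(t)},\qquad[R_z]_z\lesssim\mathcal G_z\exp\Big(-2\big(\tfrac\varepsilon8\lambda_zt-\psi(\lambda_z)\big)_+\Big).
\]
Indeed, the second bound follows from the first if $\lambda_zt<1$ or if the positive part vanishes, and from part (i) of the lemma otherwise. Taking the geometric mean, we get $[R_z]_z\lesssim\mathcal G_ze^{-I_{a_1}}$, where $a_1=\min\{a_0,\varepsilon/8\}$.

When $z$ is replaced by a point $w\in B_z$, the quantities $g$, $\psi$ and $\lambda_z$ change by bounded factors. By \eqref{robust}, there is $a\in(0,1)$ such that
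\[
[R_z]_z\lesssim\int_{B_z}g(x,w)g(w,y)\,e^{-I_a(t;x,w,y)}\,d\mu(w).
\]
Insert this in \eqref{median}. Taking $\tau=t$ gives $p\lesssim F_a$, and integrating over $\tau\in[t,2t]$ gives \eqref{av-up}.
\end{proof}

\subsection{Special cases}

\begin{proof}[Proof of Theorems \ref{th-plane} and \ref{th-plane2}]
By Example \ref{ex-A}, Assumption A holds with absolute constants and $k\ge\rho/2$. The function $m$ is constant, and $G=\frac1{2\pi}\log\coth(\rho/2)$. Lemma \ref{lem-basic}(i) therefore gives $g\simeq e^{-\rho}$. So the function $\omega_\lambda$ of the introduction is comparable to that of Definition \ref{def-psi}. Poincar\'e geodesics are bi-Lipschitz curves in $(U,k)$ and stay within bounded distance of $k$-geodesics \cite[Theorem III.H.1.7]{BH}. Hence the two versions of $\psi_{xy}$ are comparable. Apply Theorems \ref{th-res}, \ref{th-main} and \ref{th-av}, together with \eqref{robust}.
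\end{proof}

We end by computing $\psi$ in two contrasting situations.

\begin{example}[Inner uniform domains]\label{ex-iu}
Suppose that $U$ is also inner uniform, and let constants depend on this. Put $D=\delta(z)+d_U(x,z)+d_U(z,y)$. We have $\min\{\lambda\delta(w)^2,1\}\le\kappa(v)^{2\beta}e^{2\beta k(v,w)}$, so Lemma \ref{lem-basic}(ii) gives $\omega_\lambda\lesssim\kappa^{2\beta}+\kappa$. Quasihyperbolic geodesics are inner uniform curves \cite[Theorem 2.10]{BHK}. Along them, $\delta$ is thus at least a constant times the length to the nearer end. Since $2\beta\le1$, integration gives $\psi(\lambda)\lesssim1+\sqrt\lambda D$. Conversely, \eqref{omega} at $z$ and at the midpoints of the two geodesics gives $1+\psi(\lambda)\gtrsim\sqrt\lambda D$. It follows that, for each fixed $\alpha$,
\[
1+I_\alpha\simeq\frac{D^2}t+\frac t{\delta(z)^2}.
\]
So $p(t,x,y)$ is bounded above and below by expressions of the form
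\[
\frac C{t^2}\int_Ug(x,z)g(z,y)\exp\Big(-c\frac{D^2}t-c\frac t{\delta(z)^2}\Big)d\mu(z).
\]
The exponent is bounded exactly when $D\simeq\delta(z)\simeq\sqrt t$. These points $z$ are the points $x_{\sqrt t}$ of \cite{GS,LS}.
\end{example}

\begin{example}[Horns and parabolas]
Let $U=\{(u,u'):u>0,\ |u'|<f(u)\}\subset\R^2$, where $f$ is positive and Lipschitz on $[0,\infty)$ and $f'\to0$ at infinity. Let constants depend on $f$. Projection onto the axis does not decrease $\delta$, so it does not increase $k$, and the axis is a geodesic. For $v=(u,0)$ with $u\ge1$ we have $\delta(v)\simeq f(u)$. Since $f'\to0$, we also have $\delta(w)\lesssim\delta(v)e^{\beta k(v,w)}$ for all $w\in U$. Lemma \ref{lem-basic}(ii) then gives $\omega_\lambda(v)\simeq\min\{\kappa(v),\kappa(v)^2\}$. For $x=(u_1,0)$ and $y=(u_2,0)$ with $1\le u_1<u_2$ and $k(x,y)\ge1$, we conclude that
\[
\psi_{xy}(\lambda)\simeq\int_{u_1}^{u_2}\min\{\lambda f(u),\sqrt\lambda\}\,du .
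\]
The natural duration of the journey from $x$ to $y$, which is the slope of $\psi_{xy}$ at $0$, is thus comparable to the area $\int_{u_1}^{u_2}f$. This can be arbitrarily smaller than the diffusive time $|x-y|^2$.
\end{example}

\end{document}
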